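\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{con}{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Knaster's problem for orthonormal systems]{Knaster's problem for orthonormal systems\\ and maps to $\R^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous map $S^{d-1}\to\R^m$ is constant on the vertices of a regular crosspolytope of dimension at least $d-(m\log d)^C$, where $C$ is an absolute constant. Knaster's conjecture predicts $d-m+1$ orthonormal vectors in a fiber, while the earlier results gave a number of order $d/m$. We deduce theorems on inscribing crosspolytopes into several convex bodies at once and on coverings of the sphere.
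\end{abstract}

\maketitle

\section{Introduction}

The following question goes back to Knaster~\cite{kna1947}.

\begin{con}[Knaster's problem for maps]
\label{knaster}
For every continuous map $f:S^{d-1}\to\R^m$ and all points $x_1,\ldots,x_k\in S^{d-1}$ with $k\le d-m+1$ there is a rotation $\rho\in SO(d)$ such that
$$
f(\rho(x_1))=\dots=f(\rho(x_k)).
$$
\end{con}

For general configurations the answer is negative, see~\cite{babo1989,chen1998} for $m>1$ and~\cite{kasha2003,hiri2005} for $m=1$. Positive answers are known for $k=2$~\cite{hopf1944} and, when $m=1$, for certain orbits of the groups $(Z_p)^l$, see~\cite{vol1992} for odd $p$ and~\cite{kar2009} for $p=2$ and even or odd functions.

The classical case is that of orthonormal points $x_i$. For $m=1$ it was solved by Kakutani~\cite{kak1942} in dimension $3$ and by Yamabe and Yujob\^o~\cite{yayu1950} in all dimensions. Yang~\cite{yang1954} showed that a function is also constant on the ends of some $d-1$ orthogonal diameters.

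Much less is known for $m>1$. Denote by $d(k,m)$ the least $d$ such that every continuous map $S^{d-1}\to\R^m$ is constant on some $k$ orthonormal vectors. A linear projection shows that $d(k,m)\ge k+m-1$, and Conjecture~\ref{knaster} predicts equality. For prime $k$ Dold's theorem~\cite{dold1983}, applied to the Stiefel manifold, gives $d(k,m)\le(m+1)(k-1)+1$. Calculations of the cohomological index~\cite{vol1992,baku2021} improve this estimate, and the problem of finding $d(k,m)$ is stated explicitly in~\cite{baku2021}. All the upper bounds known to us are of order $mk$. We show that the factor $m$ can be replaced with a small additive term.

\begin{thm}
\label{main}
There is an absolute constant $C$ with the following property. For any $d\ge3$, $m\ge1$, and any continuous map $f:S^{d-1}\to\R^m$ there exist orthonormal vectors $e_1,\ldots,e_k$ with
$$
k\ge d-(m\log d)^C
$$
such that
$$
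f(e_1)=f(-e_1)=\dots=f(e_k)=f(-e_k).
$$
\end{thm}

In particular, for $k\ge 3$ and another absolute constant $C'$
$$
k+m-1\le d(k,m)\le k+(m\log k)^{C'}.
$$
So for orthonormal systems Knaster's conjecture is asymptotically true, $d(k,m)=(1+o(1))k$, for every fixed $m$ and even for $m$ up to a small power of $k$. No arithmetic conditions on $k$ or $d$ are needed. We do not find the exact value of $d(k,m)$, and the theorem says nothing when $m$ is comparable with $d$.

The usual Euler class argument with the group $G=(Z_2)^l$, $k=2^l$, cannot give such a bound. The formula $(e_g)_{g\in G}\mapsto(k^{-1/2}\sum_g\chi_i(g)e_g)_{i=1}^l$, where $\chi_i$ form a base of characters, maps the Stiefel manifold equivariantly to the free $G$-manifold $(S^{d-1})^l$. Hence an equivariant test map without zeros exists as soon as its dimension $m(k-1)$ exceeds $l(d-1)$.

Our proof uses topology only once, to choose a fiber of $f$ that meets many random subspaces of small dimension and is evenly distributed over the directions (Section~\ref{fiber-sec}). This step is close to Gromov's overlap theorem~\cite{gro2010}. Then we take the vectors from this fiber one at a time, keeping both properties in the orthogonal complement. The use of the Radon transform together with hypercontractivity comes from Klartag and Regev~\cite{klre2011}, and Zakharov~\cite{zak2023} applied these tools to find orthonormal systems in sets of large measure. The control of a greedy process by a matrix potential resembles~\cite{bss2012}. The difficulties here are that a fiber usually has measure zero, and that the errors must stay small during almost $d$ steps.

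\section{Related results}

In this section $C$ denotes an absolute constant, possibly larger than in Theorem~\ref{main}, and $d\ge 3$.

Kakutani's theorem was proved in order to circumscribe a cube about a convex body. The dual problem of inscribing a regular crosspolytope into a smooth body is treated in~\cite{kar2009ins,kar2009} for prime power dimensions. We do not settle the full-dimensional problem in other dimensions. But after losing a few dimensions one can handle many bodies simultaneously, with a prescribed center and without smoothness.

\begin{thm}
\label{bodies}
Let $K_1,\ldots,K_m\subset\R^d$ be convex bodies with the origin in their interiors. There is a subspace $V$ of dimension at least $d-(m\log d)^C$ with an orthonormal base $e_1,\ldots,e_k$ such that for every $i$

1) the section $K_i\cap V$ has an inscribed crosspolytope with vertices $\pm\lambda_ie_1,\ldots,\pm\lambda_ie_k$ for some $\lambda_i>0$;

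2) the orthogonal projection of $K_i$ to $V$ has a circumscribed cube, centered at the origin, with edges parallel to $e_1,\ldots,e_k$.
\end{thm}

The next consequence is a theorem of Lebesgue type. It is shown in~\cite{zak2023} that a subset of the sphere of density close enough to $1$ contains an orthonormal base. In the following statement the number of sets is arbitrary, so each of them may have small measure.

\begin{thm}
\label{cover}
Suppose $S^{d-1}$ is covered by finitely many closed sets, and no point belongs to more than $m$ of them. Then one of the sets contains $\pm e_1,\ldots,\pm e_k$, where the vectors $e_i$ are orthonormal and $k\ge d-(m\log d)^C$.
\end{thm}

Finally, the orthonormal system may be replaced with any smaller regular simplex.

\begin{thm}
\label{simplex}
Suppose that all the pairwise scalar products of $x_1,\ldots,x_k\in S^{d-1}$ are equal to the same $\alpha\in[0,1)$. Then the conclusion of Conjecture~\ref{knaster} holds for $k\le d-(m\log d)^C$.
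\end{thm}

\section{Clouds and the Radon transform}
\label{clouds-sec}

Put $s=(m+1)^2$. Let $V\subseteq\R^d$ be a subspace of dimension $j$, with the unit sphere $S(V)$ and the uniform probability measure $\sigma$ on it. The norms $\|\cdot\|_p$ refer to invariant probability measures. We write $\mu[\phi]$ for $\int\phi\,d\mu$.

For operators, $|Q|$ is the Hilbert--Schmidt norm and $\|Q\|$ is the operator norm. For a symmetric operator $Q$ on $V$ we denote by $Q^\circ$ its traceless part and put $Q(y)=\langle Qy,y\rangle$. ``Traceless'' always means symmetric with zero trace. For traceless $Q$ we have $\|Q(y)\|_2\le\sqrt2|Q|/j$. For any operator $Q$ on $V$ the mean of $|Qy|^2$ over the sphere is $|Q|^2/j$.

In this section and in Lemmas~\ref{low} and~\ref{correct} we fix $L\ge\max\{s,20\log d\}$ and assume that $j\ge L^a$, where $a$ is a large enough absolute constant. We write $X\lesssim Y$ if $|X|\le L^cY$ for an absolute constant $c$ that does not depend on $a$.

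\begin{defn}
Let $\Fl(V)$ be the space of pairs $(y,E)$, where $E\subset V$ is an $s$-dimensional subspace and $y\in S(E)$. A \emph{cloud} in $V$ is a probability measure $\mu$ on $\Fl(V)$ whose projection to the Grassmannian has a density $g(E)$ with respect to the invariant probability measure. It is a cloud \emph{on} a set $Z\subseteq S^{d-1}$ if $y\in Z$ almost surely. A cloud is \emph{regular} if $g\le e^L$. A measure on $S(V)$ is \emph{regular} if it is absolutely continuous and is the distribution of $y$ for some regular cloud.
\end{defn}

Thus a closed set carries a regular cloud if and only if a random subspace $E$ meets it with probability at least $e^{-L}$. This is possible for sets of measure zero.

Call a function on $\Fl(V)$ or $S(V)$ a \emph{polynomial of degree $\le\ell$} if its pullback to $SO(V)$ is a polynomial of degree $\le\ell$ in the matrix entries. On a sphere this is the usual notion, since the harmonics of degree greater than $\ell$ do not occur in $V^{\otimes i}$ for $i\le\ell$.

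We need the hypercontractive inequality~\cite{baem1985,gross1975}: on a closed manifold with Ricci curvature at least $\kappa>0$ the heat operator at time $t$ is a contraction from $L^2$ to $L^p$ when $e^{2\kappa t}\ge p-1$. For $SO(j)$ with the standard metric $\kappa=(j-2)/2$, and the eigenvalues of the Laplacian on polynomials of degree $\le\ell$ are at most $\ell(\ell+j-2)$. Hence for such polynomials
\begin{equation}
\label{hyper}
\|\phi\|_p\le p^{2\ell}\|\phi\|_2\qquad(p\ge2,\ \ell\le j-2).
\end{equation}

\begin{lem}
\label{moments}
Let $\mu$ be a regular cloud, and let $\phi$ be a polynomial of degree $\le\ell$ on $\Fl(V)$, $\ell\ge1$. Then
$$
\|\phi\|_{L^2(\mu)}\le e^{L/2}(\ell+1)^{s/2}\|\phi\|_2,\qquad \|\phi\|_{L^L(\mu)}\le L^{4\ell}\|\phi\|_2,
$$
the latter for $\ell\le j-2$. If $\ell\le100$, then $\|\phi\|_{L^2(\mu)}\lesssim\|\phi\|_1$, and $\phi\lesssim\|\phi\|_1$ outside a set of $\mu$-measure at most $j^{-30}$.
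\end{lem}

\begin{proof}
Polynomials of degree $\le\ell$ on $S(E)$ form a rotation-invariant space of dimension $n\le\min\{(\ell+1)^s,(s+1)^\ell\}$. So the maximum of $\phi^2$ on $S(E)$ is at most $n$ times its mean, and $\mu[|\phi|^p]\le e^Ln^{p/2}\|\phi\|_p^p$ for $p\ge2$. Take $p=2$, and then take $p=L$ and use~(\ref{hyper}). For bounded $\ell$ the norms $\|\phi\|_1$ and $\|\phi\|_2$ are equivalent by~(\ref{hyper}) and H\"older's inequality. The last claim is Markov's inequality for $|\phi|^L$.
\end{proof}

Write a cloud as $\mu=g(E)\,dE\,\lambda_E(dy)$ with probability measures $\lambda_E$ on $S(E)$. For $x\in S(V)$ define the \emph{restriction} $\mu_x$ by the same formula, with $dE$ replaced by the invariant probability measure on the subspaces of $V\cap x^\perp$. The average of $\mu_x$ over $x$ is $\mu$. So every property that holds $\mu$-almost everywhere also holds $\mu_x$-almost everywhere for almost all $x$.

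For $h\in L^2(\mu)$ put $\cR h(x)=\mu_x[h]$. This is an even function with mean $\mu[h]$. Denote its harmonic component of degree $2i$ by $\cR_ih$.

\begin{lem}
\label{radon}
Let $\mu$ be a regular cloud and $\nu$ a regular measure. For $1\le t\le20$
$$
\Big\|\cR h-\sum_{i<t}\cR_ih\Big\|_{L^2(\nu)}\lesssim j^{-t}\|h\|_{L^2(\mu)}.
$$
If $\Pi$ is the $\mu$-mean of the orthogonal projection to $E$, then $|\Pi^\circ|\lesssim1/j$ and
\begin{equation}
\label{level2}
(\cR_11)(x)=-\frac{j(j+2)}{2(j-s)}\,\Pi^\circ(x).
\end{equation}
\end{lem}

\begin{proof}
Let $P$ be a homogeneous harmonic polynomial of degree $2i$, and let $\bar P(E)$ be its mean over $S(E)$. This mean is the $i$-th power of the Laplacian of $E$ applied to $P$, divided by $2^ii!\,s(s+2)\cdots(s+2i-2)$. The Laplacians of $E$ and $E^\perp$ act on harmonic polynomials with opposite signs. Therefore $\bar P(E^\perp)=\kappa_i\bar P(E)$, and by Fubini's theorem
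\begin{equation}
\label{kappa}
\sigma[P\cdot\cR h]=\kappa_i\,\mu[h\bar P],\qquad \kappa_i=(-1)^i\prod_{u=0}^{i-1}\frac{s+2u}{j-s+2u}.
\end{equation}
Let $b_i$ be either of the two constants in Lemma~\ref{moments} for $\ell=2i$. Since $\|\bar P\|_2\le\|P\|_2$, we get $\|\cR_ih\|_2\le|\kappa_i|b_i\|h\|_{L^2(\mu)}$. A second application of that lemma gives
$$
\|\cR_ih\|_{L^2(\nu)}\le|\kappa_i|b_i^2\|h\|_{L^2(\mu)}.
$$
For $i\le L^2$ take $b_i=L^{8i}$, then $|\kappa_i|b_i^2\le(6L^{18}/j)^i$. For larger $i$ take $b_i^2=e^L(2i+1)^s$. The ratio of consecutive terms shows that $|\kappa_i|(2i+1)^{s+2}$ decreases for $i\ge L^2$, so these terms sum to at most
$$
e^L(6L^2/j)^{L^2}(3L^2)^{L+2}\le j^{-100}.
$$
The harmonic series of $\cR h$ thus converges in $L^2(\sigma)$ and in $L^2(\nu)$, and the limits agree because $\nu$ is absolutely continuous. This proves the first claim.

For traceless $Q$ we have $\langle\Pi^\circ,Q\rangle=s\,\mu[\bar Q]\lesssim|Q|/j$. Formula~(\ref{level2}) follows from~(\ref{kappa}), since the reproducing kernel of quadratic harmonics is $\frac{j(j+2)}2(\langle x,z\rangle^2-1/j)$.
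\end{proof}

The next lemma says that a restriction hardly changes the low moments. The uniformity in $h$ is essential.

\begin{lem}
\label{compare}
Let $\mu$ be a regular cloud and $\nu$ a regular measure. The following holds for all $x$ outside a set of $\nu$-measure at most $j^{-10}$. For every homogeneous polynomial $h(y)$ of degree $0$, $2$, or $4$ on $V'=V\cap x^\perp$, extended to $V$ by the orthogonal projection,
$$
\mu_x[h]-\mu[h]\lesssim\frac1j\,\|h\|_{L^2(S(V'))}.
$$
\end{lem}

\begin{proof}
Normalize $\|h\|_{L^2(S(V'))}=1$. Let $\rho$ be the polynomial of degree $\le44$ on $\Fl(V)$ such that $\mu[\phi]=\int\phi\rho$ for all polynomials $\phi$ of degree $\le44$. Lemma~\ref{moments} gives $\|\rho\|_2\lesssim1$.

Let $h_0$ be a monomial of degree $\le4$ in $y$. By~(\ref{kappa}) the functions $\mu_x[h_0]$ and $\int_{\Fl(V')}h_0\rho$ of $x$ have the same harmonics of degree $\le40$. Apply Lemma~\ref{radon} to $\mu$ and to the invariant cloud: the difference of these functions has $L^2(\nu)$-norm $\lesssim j^{-20}$. Outside a set of measure $j^{-15}$ this difference is at most $j^{-10}$ for all the monomials. The sum of absolute values of the coefficients of $h$ is $O(j^4)$. So we may replace $\mu_x[h]$ with $\int_{S(V')}hp_x$, where $p_x(y)$ is the mean of $\rho(y,E)$ over all $E$ with $y\in E\subset V'$.

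Let $p(y)$ be the mean of $\rho(y,E)$ over all $E\ni y$, so that $\mu[h]=\sigma[hp]$. For fixed $y$ the function $x\mapsto p_x(y)$ is a transform of the same type in $V\cap y^\perp$. By~(\ref{kappa}), with $j-1$ and $s-1$ in place of $j$ and $s$, its $L^2$-distance from the constant $p(y)$ is at most $\frac s{j-s}\|\rho(y,\cdot)\|_2$. Hence the nonnegative polynomial $x\mapsto\int_{S(V')}(p_x-p)^2$, of degree $\le88$, has mean $\lesssim j^{-2}$. By Lemma~\ref{moments} it is $\lesssim j^{-2}$ outside a set of measure $j^{-30}$, and we may replace $p_x$ with $p$.

It remains to compare the means of $h\phi$ over $S(V')$ and $S(V)$, where $\phi$ is the harmonic component of $p$ of some degree $\ell\le44$, viewed as a homogeneous polynomial. Let $r=\deg h$, let $G$ be the standard Gaussian vector in $V$, and let $G'$ be its projection to $V'$. The two means are
$$
\frac{\E\,h(G')\phi(G')}{\E|G'|^{r+\ell}}=\frac{\E\,h(G')\,(e^{-\partial_x^2/2}\phi)(G)}{\E|G'|^{r+\ell}}\qquad\text{and}\qquad\frac{\E\,h(G')\phi(G)}{\E|G|^{r+\ell}}.
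$$
Both denominators are $j^{(r+\ell)/2}(1+O(1/j))$. The gradient is a bounded operator on polynomials of bounded degree in the Gaussian $L^2$-norm, uniformly in the dimension. So the difference of the means is
$$
O\Big(j^{-1}\|\phi\|_2+j^{-\ell/2}\big(\E(\partial_x^2\phi(G))^2\big)^{1/2}\Big).
$$
Here $\E(\partial_x^2\phi(G))^2$ is a quartic polynomial in $x$. The Hessian of $\phi$ is traceless, so the $\sigma$-mean of this polynomial is
$$
\frac{2\,\E|\operatorname{Hess}\phi(G)|^2}{j(j+2)}=O(j^{\ell-2}\|\phi\|_2^2).
$$
One more application of Lemma~\ref{moments} completes the proof.
\end{proof}

\section{Choosing the fiber}
\label{fiber-sec}

For $c\in\R^m$ put
$$
Z_c=\{y\in S^{d-1}:f(y)=f(-y)=c\}.
$$
For a cloud $\mu$ in a space of dimension $j$ denote $M(\mu)=j\,\mu[yy^T]$. For the invariant cloud this is the identity operator. If $f$ is linear, then $Z_c$ lies in a proper subspace, so we can only hope to bound $M(\mu)$ from above.

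\begin{lem}
\label{fiber}
There exist $r,L_0\le(2m)^{O(1)}$ such that for $d\ge2r$ some $Z=Z_c$ has the following property. For every positive semidefinite operator $W$ with $\tr W\le1/(2m+2)$ there is a cloud $\mu$ on $Z$ in $\R^d$ with $g\le e^{L_0}$, and a positive semidefinite operator $\Delta$ with $\tr\Delta\le2r$, such that $M(\mu)+W+\Delta$ is scalar.
\end{lem}

\begin{proof}
Put
\begin{gather*}
\beta=\frac1{3(m+1)2^mm!},\qquad u=4s\log\frac{4s^2}\beta,\qquad T=16u^2,\\
r=(6u+3)T,\qquad L_0=sT^2+2\log\frac2\beta,
\end{gather*}
and $k=d-r$. Let $\mathcal C_c$ be the convex set of clouds on $Z_c$ with $g\le e^{L_0}$. It suffices to find $c$ such that for each $W$ some $\mu\in\mathcal C_c$ satisfies $k\mu[yy^T]\le I-W$, because then we can take $\Delta=\frac dkI-W-M(\mu)$. Assume that there is no such $c$. Let $K\subset\R^m$ be a cube, centered at the origin and containing the image of $f$ in its interior.

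\emph{Separating forms.} For each $c\in K$ the separation theorem gives some $W$ and a positive semidefinite $Y$ with $\tr Y=1$ such that
$$
k\mu[Y(y)]>1-\langle W,Y\rangle\quad\text{for all }\mu\in\mathcal C_c.
$$
If $\mathcal C_c$ is empty, any pair will do. The set $\{(c,\mu):\mu\in\mathcal C_c\}$ is compact in the weak topology, so the same pair serves for all nearby $c$. Glue such operators $Y_i$ by a partition of unity $\lambda_i$ of multiplicity at most $m+1$, and put $Y_c=\sum\lambda_i(c)Y_i$. Since $\lambda_i\langle W_i,Y_i\rangle\le\langle W_i,Y_c\rangle\le\|Y_c\|/(2m+2)$, we obtain
$$
k\mu[Y_c(y)]>\theta_c:=1-\|Y_c\|/2\quad\text{for all }\mu\in\mathcal C_c.
$$
The operator $H=kY_c/\theta_c-I$ depends on $c$ continuously and satisfies
$$
H\ge-I,\qquad \tr H=-r+\frac{k\|Y_c\|}{2\theta_c}\le-r+\frac{|H|+1}2 .
$$
A random $s$-dimensional subspace meets $Z_c\cap\{H(y)\le0\}$ with probability less than $e^{-L_0}$. Otherwise a measurable choice of a point in the intersection would give $\mu\in\mathcal C_c$ with $k\mu[Y_c(y)]\le\theta_c$.

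\emph{Gaussian vectors that avoid the fiber.} Put $t=\min\{1/4,T/|H|\}$ and $\Sigma_c=(I+tH)^{-1}$. Let the $s$ columns of a matrix $G$ be independent centered Gaussian vectors with covariance $\Sigma_c$. We claim that their span meets $Z_c$ with probability less than $\beta$.

Let $h_i$ be the eigenvalues of $H$, and put
$$
v_i=\frac{h_i}{1+th_i},\qquad S=\sum_i\frac{th_i^2}{1+th_i}.
$$
Then $\sum v_i=\tr H-S$ and $|v|^2\le4S/(3t)$. The matrix $G^THG$ is distributed as $\sum v_i\xi_i\xi_i^T$ with independent standard Gaussian $\xi_i\in\R^s$. By Gaussian hypercontractivity, applied to each entry, it lies within $u|v|$ of $(\sum v_i)I$ in the operator norm with probability at least $1-\beta/4$.

If $t=T/|H|$, then $S\ge|H|T/(1+T)\ge3|H|/4$ and $tS\ge3T/4$. Hence $\sum v_i\le-S/3\le-u|v|$. If $t=1/4$, then $|H|\le4T$, $|v|\le6T$, and $\sum v_i\le-r+2T+1\le-u|v|$. So in both cases $H(y)\le0$ on the span with probability at least $1-\beta/4$.

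The density of $G$ with respect to the standard Gaussian measure has the second moment
$$
\prod_i\Big(\frac{1+th_i}{\sqrt{1+2th_i}}\Big)^s\le\exp(st^2|H|^2)\le e^{sT^2}.
$$
By the Cauchy--Schwarz inequality the span meets $Z_c\cap\{H(y)\le0\}$ with probability at most $e^{(sT^2-L_0)/2}=\beta/2$. The claim follows.

\emph{A continuous choice.} Let $\tilde Z_c$ be the radial projection of $\Sigma_c^{-1/2}Z_c$ to the sphere. These sets form a closed family over $K$, and each of them meets the span of $s$ standard Gaussian vectors with probability less than $\beta$. By compactness the same bound holds for $\bigcup_{c\in\tau}\tilde Z_c$ whenever $\tau\subset K$ has small enough diameter.

Cut $K$ into small equal cubes, and triangulate them in the standard way, into $m!$ simplices each. To the vertices assign independent standard Gaussian $d\times(m+1)$ matrices. Call an $m$-simplex $\tau$ bad if the $s$ columns at its vertices are linearly dependent or their span meets $\bigcup_{c\in\tau}\tilde Z_c$. This event has probability less than $\beta$, and $\tau$ shares a vertex with at most $(m+1)2^mm!$ simplices, including itself. By the Lov\'asz local lemma~\cite{alsp} there is an assignment without bad simplices.

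Extend the matrices affinely over the simplices and multiply them by $\Sigma_c^{1/2}$. We obtain injective linear maps $A_c:\R^{m+1}\to\R^d$, continuous in $c$, whose images miss $Z_c$. For $z\in S^m$ put $y=A_cz/|A_cz|$. Then
$$
(c,z)\mapsto\Big(\frac{f(y)+f(-y)}2-c,\ f(y)-f(-y)\Big)
$$
is a nowhere zero section of the bundle $\R^m\oplus\gamma^{\oplus m}$ over $K\times\R P^m$, where $\gamma$ is the canonical line bundle. The linear homotopy joins it to the section $(-c,z_1,\ldots,z_m)$ without zeros over $\partial K\times\R P^m$. The latter section has a single zero, which is transversal. So the relative Euler class modulo $2$ is nonzero, which is a contradiction.
\end{proof}

\section{Correcting the second moments}

The deficit $\Delta$ in Lemma~\ref{fiber} may have large rank, and we need to make the rank small. For a cloud $\mu$ in $V$ and a linear map $F:\R^R\to V$ denote
$$
D(\mu,F)=(M(\mu)+FF^T)^\circ .
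$$
We can change $D$ by reweighting $\mu$ or by moving $F$. The effect of these operations is described by the following positive semidefinite form on traceless operators:
$$
[B,Q]=j^2\Cov_\mu(B(y),Q(y))+4\langle BF,QF\rangle,\qquad[Q]=[Q,Q]^{1/2}.
$$
This form can be degenerate, for example when the cloud lies on a quadric. Let $\cQ$ be the span of its eigenvectors with eigenvalues less than $1$, with respect to the Hilbert--Schmidt product.

\begin{lem}
\label{low}
If $\mu$ is regular and $|D(\mu,F)|\le1/8$, then $\dim\cQ\lesssim1$.
\end{lem}

\begin{proof}
Write $M=M(\mu)$ and $D=D(\mu,F)$. Lemma~\ref{moments} gives $|M^\circ|\lesssim1$. Put $X=|G|y$, where $y$ is distributed according to $\mu$ and $G$ is an independent standard Gaussian vector in $V$. Let $H_4$ be the tensor of Hermite polynomials of degree $4$, and put $N=\E H_4(X)$.

For a unit symmetric tensor $t$ the mean of $\langle t,H_4(|G|y)\rangle$ over $G$ is a polynomial of degree $\le4$ in $y$, with $L^2(\sigma)$-norm at most $\sqrt{24}$. So $|N|\lesssim1$ by Lemma~\ref{moments}. For traceless $Q$ there is an identity
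$$
Q(X)^2=\langle H_4(X),Q\otimes Q\rangle+4(|QX|^2-|Q|^2)+2|Q|^2 .
$$
Take the expectations and use $\E XX^T=M\ge I+D-FF^T$ to obtain
$$
(1+2/j)\,j^2\mu[Q(y)^2]+4|QF|^2\ge\tfrac32|Q|^2+\langle N,Q\otimes Q\rangle .
$$
The left hand side is at most $(1+2/j)([Q]^2+\langle M^\circ,Q\rangle^2)$. Summing over an orthonormal base of $\cQ$, we get for $n=\dim\cQ$
$$
(1+2/j)(n+|M^\circ|^2)\ge\tfrac32n-|N|\sqrt n .
$$
Hence $n\lesssim1$.
\end{proof}

\begin{lem}
\label{correct}
Let $\mu$ be regular, and let $B$ be traceless with $|B|\le L^{-c_0}$, where $c_0$ is a large absolute constant. Put $\psi(y)=j(B(y)-\mu[B(y)])$, and define a traceless $S$ by $\langle S,Q\rangle=[B,Q]$. There is a function $\phi(y)$ with $0\le\phi\le2$, $\mu[\phi]=1$, and $|\phi-1|\le|\psi|+j^{-10}$, such that
$$
D(\phi\mu,F+2BF)=D(\mu,F)+S+4(BFF^TB)^\circ+O(j^{-10}).
$$
\end{lem}

\begin{proof}
By Lemma~\ref{moments} we have $\|\psi\|_2\lesssim|B|$, and $|\psi|\le1/2$ outside a set of measure $j^{-30}$. Also $|\psi|\le2j$ everywhere. Let $\psi_0$ be equal to $\psi$ where $|\psi|\le1/2$ and to zero elsewhere, and put $\phi=1+\psi_0-\mu[\psi_0]$. Then $\mu[|\phi-1-\psi|]\le4j^{-29}$. For the weight $1+\psi$ the formula holds without an error term, as is seen by pairing it with a traceless $Q$.
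\end{proof}

\begin{lem}
\label{start}
There exist $L_1,R\le(m\log d)^{O(1)}$ with the following property. If $d\ge(m\log d)^{C}$ for a large absolute constant $C$, and $Z$ is the set from Lemma~\ref{fiber}, then there is a cloud $\mu$ on $Z$ in $\R^d$ with $g\le e^{L_1}$, and a map $F:\R^R\to\R^d$, such that $|D(\mu,F)|\le2/d$.
\end{lem}

\begin{proof}
Use the preceding lemmas with $V=\R^d$ and $L=L_1=L_0+r+20\log d$. Let $b$ be a large absolute constant. We keep a cloud $\mu$ on $Z$ and a relation
\begin{equation}
\label{relation}
(M(\mu)+FF^T+\Delta)^\circ=0,\qquad\Delta\ge0,\quad\tr\Delta\le\delta,
\end{equation}
where the equality holds up to an error of at most $d^{-5}$. Lemma~\ref{fiber} with $W=0$ provides it for $F=0$ and $\delta=2r$. We describe a round that halves $\delta$, at most doubles the bound on $g$, adds $L^{O(1)}$ columns to $F$, and adds $O(d^{-10})$ to the error. After at most $3\log d$ rounds we have $\delta\le1/d$, which proves the lemma. All the clouds met on the way are regular.

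Put $\theta=\delta L^{-b}$. First move the spectral part of $\Delta$ with eigenvalues greater than $\theta$ into $FF^T$; this adds at most $L^b$ columns. Now $|\Delta|\le\sqrt{\delta\theta}$, so Lemma~\ref{low} applies.

Consider the operators $\Delta_1$ that are diagonal in an eigenbase of $\Delta$, have eigenvalues in $[0,\theta]$, and have the same scalar products as $\Delta$ with $I$ and with all elements of $\cQ$. They form a nonempty polytope, and we take its vertex as $\Delta_1$. It has at most $\dim\cQ+1$ eigenvalues in $(0,\theta)$ and at most $L^b$ eigenvalues equal to $\theta$. So its rank is $L^{O(1)}$.

The operator $S=\Delta-\Delta_1$ is traceless, orthogonal to $\cQ$, and $|S|\le2\sqrt{\delta\theta}$. Hence there is a traceless $B$ with $[B,\cdot]=\langle S,\cdot\rangle$, $|B|\le|S|$, and $[B]\le|S|$. Lemma~\ref{correct} gives $\mu'=\phi\mu$ and $F'=F+2BF$ with
$$
(M(\mu')+F'F'^T+\Delta_1)^\circ=W_1^\circ,\qquad W_1=4BFF^TB,
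$$
up to the error. Here $W_1\ge0$ and $\tr W_1\le[B]^2\le4\delta\theta$.

Put $p=8(m+1)\delta\theta$. Apply Lemma~\ref{fiber} to $W=(1-p)W_1/p$, obtaining $\mu''$ and $\Delta''$. The cloud $(1-p)\mu'+p\mu''$ satisfies~(\ref{relation}) with $(1-p)(F'F'^T+\Delta_1)$ in place of $FF^T$ and $p\Delta''$ in place of $\Delta$. Finally, $\tr(p\Delta'')\le2rp\le\delta/2$ when $b$ is large.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $d\ge(m\log d)^C$, otherwise there is nothing to prove. Take $Z$, $L_1$, $R$ from Lemma~\ref{start}, with $R\ge1$, and put
$$
L=20sRL_1\log d .
$$
We choose a large absolute constant $b$ and then a larger absolute constant $a$. The constants hidden in $\lesssim$ depend on neither of them. For a subspace $V$ of dimension $j$ put $\epsilon_j=L^b/j$ and
$$
\Phi(V)=\inf_{\mu,F}\Big(\log\int g^2\,dE+\epsilon_j^{-2}|D(\mu,F)|^2\Big),
$$
where $\mu$ runs over the clouds on $Z$ in $V$, and $F$ runs over the linear maps $\R^R\to V$. Both summands are nonnegative. Lemma~\ref{start} gives $\Phi(\R^d)\le L_1+4$.

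\begin{lem}
\label{step}
Suppose $j\ge L^a+1$ and $\Phi(V)\le L/2$. For any $\delta>0$ there is $x\in S(V)$ at distance at most $\delta$ from $Z$ such that
$$
\Phi(V\cap x^\perp)\le\Phi(V)+\frac{5sR}j .
$$
\end{lem}

The theorem follows from this lemma. Indeed, we can apply it successively until the dimension drops below $L^a+1$, because the potential never exceeds $L_1+4+5sR\log d\le L/2$. We obtain at least $d-L^a-1$ orthonormal vectors within distance $\delta$ of $Z$. Letting $\delta\to0$ and passing to a limit, we obtain such vectors in $Z$. It remains to recall that $Z=Z_c$ and $L\le(m\log d)^{O(1)}$.

\begin{proof}[Proof of Lemma~\ref{step}]
Write $\epsilon=\epsilon_j$, $w=\epsilon_j^{-2}$, and $w'=\epsilon_{j-1}^{-2}=w(1-1/j)^2$. For a quadratic form we abbreviate $\mu[Q(y)]$ to $\mu[Q]$.

\emph{Step 1. The optimal pair.} For a pair $(\mu,F)$ denote
$$
J=\int g^2\,dE=\mu[g],\qquad M=M(\mu),\qquad\Delta=FF^T,\qquad D=D(\mu,F).
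$$
Then $M+\Delta=\tau I+D$, where $\tau=1+\tr\Delta/j$. Since $M\ge0$ and $\tr\Delta\le R\|\Delta\|$, we have $\|\Delta\|\le(1+|D|)/(1-R/j)$. So $F$ is bounded on the sublevel sets, and the infimum is attained by weak compactness and lower semicontinuity. Fix an optimal pair. It satisfies
$$
J\le e^{L/2},\qquad|D|\le\sqrt L\,\epsilon\le j^{-1/2},\qquad\tr\Delta\le2R .
$$
Varying $F$ we get $DF=0$, and so $|D|^2=\langle M,D\rangle=j\mu[D]$. Varying $\mu$ by bounded weights of mean zero we get
\begin{equation}
\label{stationary}
g(E)/J+wjD(y)=1+w|D|^2\qquad\mu\text{-almost everywhere}.
\end{equation}
In particular $g\le Jj^4$. Hence $\mu$ and $\tilde\mu=g\mu/J$ are regular clouds, and their restrictions remain regular after multiplication by a factor at most $2$.

\emph{Step 2. A random vector.} We may assume that $\delta\le j^{-20}$. Take $y$ from the cloud $\mu$ and apply to it an independent random rotation of $V$, which has a continuous density and is within $\delta$ of the identity. Call the result $x$ and its distribution $\nu$. This is a regular measure, and $x$ is within $\delta$ of $Z$. For any symmetric $Q$ the mean and the standard deviation of $Q(x)$ differ from those of $Q(y)$ by at most $2\delta|Q|$.

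Let $\Omega$ be the set of $x$ for which the conclusion of Lemma~\ref{compare} holds for both $\mu$ and $\tilde\mu$, the restriction $\mu_x$ is concentrated on $Z$ and satisfies~(\ref{stationary}), and
\begin{equation}
\label{typical}
|F^Tx|\lesssim j^{-1/2},\qquad|Dx|\lesssim|D|j^{-1/2},\qquad D(x)\lesssim|D|/j .
\end{equation}
By Lemmas~\ref{moments} and~\ref{compare} we have $\nu(\Omega)\ge1-j^{-9}$.

For $x\in\Omega$ let $P$ be the orthogonal projection to $V'=V\cap x^\perp$. The masses $\alpha=\mu_x[1]$ and $\tilde\alpha=\tilde\mu_x[1]$ differ from $1$ by $\lesssim1/j$. So $\bar\mu=\mu_x/\alpha$ is a regular cloud on $Z$ in $V'$. Let $[\cdot,\cdot]'$ be the form on $V'$ associated with the pair $(\bar\mu,PF)$. For a traceless $Q$ on $V'$, extended by zero, put
$$
e(Q)=\langle M(\bar\mu)-M,Q\rangle .
$$
Lemma~\ref{compare}, applied to $Q(y)$ and $Q(y)^2$, gives
\begin{equation}
\label{rough}
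e(Q)\lesssim|Q|/j,\qquad [Q]'^2-[Q]^2\lesssim|Q|^2/j .
\end{equation}

\emph{Step 3. The error is small in the directions that are hard to correct.} We claim that there is a function $\eta(x)$ with $\int_\Omega\eta^2\,d\nu\lesssim j^{-2}$ such that
\begin{equation}
\label{fine}
|e(Q)|\le\eta(x)\big([Q]'^2+|Q|^2/j\big)^{1/2}\quad\text{for all traceless }Q\text{ on }V'.
\end{equation}

Fix a traceless $Q$ on $V$. Its orthogonal projection to the traceless operators on $V'$ is
$$
Q^x=PQP+\frac{Q(x)}{j-1}P .
$$
Since $Q^x-Q$ is traceless, we have
$$
e(Q^x)=(j-1)(\bar\mu[Q]-\mu[Q])+(Q(x)-\mu[Q])-\langle D-\Delta,Q^x-Q\rangle .
$$
We estimate the three terms in $L^2(\Omega,\nu)$. The standard deviation of $Q(y)$ with respect to $\mu$ is at most $[Q]/j$. So the first term is $\lesssim[Q]/j$ by Lemma~\ref{radon} with $t=1$ and $h=Q(y)-\mu[Q]$. The second term is at most $[Q]/j+2\delta|Q|$. For the third term put $N=D-\Delta$, then
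$$
\langle N,Q^x-Q\rangle=-2\langle Dx,Qx\rangle+2\langle F^Tx,(QF)^Tx\rangle+Q(x)\Big(N(x)+\frac{\tr N-N(x)}{j-1}\Big).
$$
By~(\ref{typical}) and Lemma~\ref{moments} its norm is $\lesssim|D||Q|/j+|QF|/j+|Q|/j^2$. Altogether
$$
\int_\Omega e(Q^x)^2\,d\nu\lesssim j^{-2}\big([Q]^2+|Q|^2/j\big).
$$

Take a base $Q_i$ of $\cQ$, orthonormal for the form $[Q]^2+|Q|^2/j$, and put $\eta_1^2=\sum_ie(Q_i^x)^2$. By Lemma~\ref{low}, $\int_\Omega\eta_1^2\,d\nu\lesssim j^{-2}$. Now decompose a traceless $Q$ on $V'$ as $Q=A_1+A_2$ with $A_1\in\cQ$ and $A_2\perp\cQ$. Then $Q=A_1^x+A_2^x$, $[A_1]\le[Q]$, and $|A_2|\le[Q]$. Therefore
$$
|e(A_1^x)|\le\eta_1\big([Q]^2+|Q|^2/j\big)^{1/2},\qquad e(A_2^x)\lesssim[Q]/j,
$$
the latter by~(\ref{rough}). The second part of~(\ref{rough}) allows us to replace $[Q]$ with $[Q]'$, and~(\ref{fine}) is proved.

\emph{Step 4. The new pair.} Define a traceless $B$ on $V'$ by
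$$
[B,Q]'+\epsilon\langle B,Q\rangle=-e(Q)\quad\text{for all traceless }Q\text{ on }V',
$$
and put $\beta^2=[B]'^2+\epsilon|B|^2=-e(B)$. From~(\ref{fine}) and~(\ref{rough}) we get
$$
\beta\le\eta,\qquad|B|\lesssim\frac1{\epsilon j}=L^{-b},\qquad\beta^2\lesssim\frac1j .
$$
So Lemma~\ref{correct} applies in $V'$. It gives $\mu'=\phi\bar\mu$ and $F'=PF+2BF$. Since $\langle D(\bar\mu,PF),Q\rangle=\langle D,Q\rangle+e(Q)$, we obtain
$$
D':=D(\mu',F')=D^x+W,\qquad W=-\epsilon B+4(B\Delta B)^\circ+O(j^{-9}).
$$
Here $W$ is a traceless operator on $V'$ with
$$
|W|\lesssim1/j,\qquad|W|^2\lesssim\epsilon\beta^2+j^{-18}.
$$
The operator $D-D^x$ is orthogonal to $W$, and $|D-D^x|^2\le2|Dx|^2$. Putting $\lambda=\langle D,D'-D\rangle=\langle D,W\rangle-|D-D^x|^2$, we have
\begin{equation}
\label{penalty}
|D'|^2\le|D|^2+2\lambda+2|Dx|^2+|W|^2,\qquad\lambda\lesssim|D|/j .
\end{equation}

We need an exact expression for $\lambda$. Write $D'=M(\mu')+F'F'^T-\tau'P$, where $\tau'-1\lesssim1/j$. Using $\langle D,P\rangle=-D(x)$ and $|D|^2=j\mu[D]$, we find
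\begin{equation}
\label{lambda}
\lambda=(j-1)(\mu'[D]-\mu[D])+(D(x)-\mu[D])+\zeta,
\end{equation}
where $\zeta=(\tau'-1)D(x)+\langle D,F'F'^T\rangle$. Since $DF=0$, in the last term $F'$ can be replaced with $F'-F=-xx^TF+2BF$. Now~(\ref{typical}) and $2|BF|\le\beta$ give
$$
\zeta\lesssim|D|(j^{-2}+\beta/j+\beta^2)\lesssim|D|(j^{-2}+\beta^2).
$$

\emph{Step 5. The change of the potential.} Let $J'$ be the integral of the squared density of $\mu'$ over the Grassmannian of $V'$. By Jensen's inequality for the measures $\lambda_E$ we have $J'\le\mu_x[g\phi^2/\alpha^2]$. Hence
$$
\log\frac{J'}J\le\frac{J'}J-1\le\tilde\mu_x[(\phi/\alpha-1)^2]+\frac2J(\mu'[g]-\mu[g])+1-\tilde\alpha .
$$
The cloud $\tilde\mu_x/\tilde\alpha$ is regular. So by Lemmas~\ref{correct} and~\ref{moments} the first term on the right is $\lesssim|B|^2+j^{-2}\le\beta^2/\epsilon+j^{-2}$. By~(\ref{stationary}) and~(\ref{lambda}) the second term equals
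$$
-2wj(\mu'[D]-\mu[D])=-\frac{2wj}{j-1}\big(\lambda-(D(x)-\mu[D])-\zeta\big).
$$
When we add~(\ref{penalty}) multiplied by $w'$, the terms with $\lambda$ cancel up to $O(w|\lambda|/j)$. Using $w|D|\lesssim1/\epsilon$ and $w=\epsilon^{-2}$, we arrive at
\begin{equation}
\label{change}
\Phi(V')-\Phi(V)\le U(x)+L^c\,\frac{j^{-2}+\eta(x)^2}\epsilon\qquad(x\in\Omega),
\end{equation}
where $c$ does not depend on $a$ and $b$, and
$$
U(x)=1-\tilde\mu_x[1]+\frac{2wj}{j-1}(D(x)-\mu[D])+w'(|D|^2+2|Dx|^2)-w|D|^2 .
$$
The integral of the last term of~(\ref{change}) over $\Omega$ is $\lesssim1/(\epsilon j^2)=L^{-b}/j$. For large $b$ it is at most $1/j$.

It remains to average $U$. Up to errors that are negligible by the choice of $\delta$, we have $\nu[xx^T]=M/j$. So the term with $D(x)-\mu[D]$ has mean zero, and $\nu[|Dx|^2]\le(\tau+|D|)|D|^2/j$. Since $w'(1+2/j)\le w$ and $w|D|^2\le L$, the mean of the last two terms of $U$ is at most
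$$
\frac{2L(\tau-1+|D|)}j\lesssim j^{-3/2}.
$$
Let $\Pi$ be the operator of Lemma~\ref{radon} for the cloud $\tilde\mu$. It is positive semidefinite with trace $s$, so $\Pi^\circ\ge-(s/j)I$, and
$$
\nu[\Pi^\circ(x)]=\frac{\langle\Pi^\circ,D\rangle-\langle\Pi^\circ,\Delta\rangle}j\le\frac{|\Pi^\circ||D|}j+\frac{2sR}{j^2}.
$$
By~(\ref{level2}) and Lemma~\ref{radon} with $t=2$, the mean of $1-\tilde\mu_x[1]$ exceeds $2sR/j$ by at most $L^{O(1)}j^{-3/2}$. Finally, $\|U\|_{L^2(\nu)}\lesssim j^2$, so the integral of $U$ over the complement of $\Omega$ is $\lesssim j^{-5/2}$.

Thus for large $a$ the integral of the right hand side of~(\ref{change}) over $\Omega$ is at most $(2sR+2)/j$. Since $\nu(\Omega)\ge1/2$ and $s\ge4$, some $x\in\Omega$ satisfies the required inequality.
\end{proof}

\section{Proofs of the corollaries}

To prove Theorem~\ref{bodies}, apply Theorem~\ref{main} to the map $S^{d-1}\to\R^{2m}$ formed by the radial functions and the support functions of $K_1,\ldots,K_m$, and let $V$ be the span of $e_1,\ldots,e_k$. The equalities for the radial functions give the inscribed crosspolytopes. The support function of the projection of $K_i$ to $V$ is the restriction of that of $K_i$, so the remaining equalities give the circumscribed cubes.

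To prove Theorem~\ref{cover}, replace the sets with their open $\delta$-neighborhoods. For small $\delta$ the multiplicity is still at most $m$. A partition of unity maps the sphere to the nerve of this covering, so that every fiber lies in one of the neighborhoods. The nerve has dimension at most $m-1$ and embeds into $\R^{2m-1}$. By Theorem~\ref{main} one of the neighborhoods contains the required vectors. It remains to let $\delta\to0$ and use compactness.

To prove Theorem~\ref{simplex}, fix a unit vector $u$ and apply Theorem~\ref{main} to the map
$$
e\mapsto f(\sqrt\alpha\,u+\sqrt{1-\alpha}\,e)
$$
on the unit sphere of $u^\perp$. The points $\sqrt\alpha\,u+\sqrt{1-\alpha}\,e_i$ lie in one fiber of $f$ and have the same Gram matrix as the points $x_i$. Since $k<d$, one configuration is taken to the other by an element of $SO(d)$.

\end{document}
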